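\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\d}{\,\mathrm{d}}

\title{On the spectral large sieve for $\GL_n$ in short windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to bounded factors, the norm of the large sieve for the Fourier coefficients of Hecke--Maass cusp forms for $\GL_n(\Z)$ with spectral parameter in a window around a regular point. The result covers every rank, every length, and every radius from a large constant upwards. For $n\ge3$ the norm exceeds the sum of the length and the size of the family in a long range. The proof compares different representations of $\GL_n(\R)$ in a common Kirillov model and then counts primitive lattice points in thin boxes. As an application we obtain a density theorem for windows of bounded radius.
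\end{abstract}

\maketitle

\section{Introduction}

A large sieve inequality measures the orthogonality of the coefficients in a family of automorphic forms. For a family of size $M$ and sums of length $N$, the best constant one can hope for is about $M+N$. The problem is hardest for small families, and these carry the most information about individual forms.

For $\GL_2(\Z)$ the constant $M+N$ is attained up to an $\epsilon$-power. This is due to Deshouillers and Iwaniec \cite{DI} for the full spectrum and to Jutila \cite{Ju} for short windows. Several other families are known not to attain it; see \cite{IL,DR,FDH}.

For $\GL_3(\Z)$, take a bounded window at height $T$, so that $M\asymp T^3$. After work of Blomer \cite{Bl1} and Young \cite{Y1}, Blomer and Buttcane \cite{BB} obtained the constant $(T^3+T^2N)^{1+\epsilon}$. They also showed that Eisenstein series obstruct the bound $M+N$. For cusp forms alone, Young \cite{Y2} obtained $(T^5+T^2N^{2/3}+N)^{1+\epsilon}$. He asked for results on windows of general radius, for a direct treatment of all Fourier coefficients, and whether $T^2N$ can be lowered to $TN$.

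In general rank, the Kuznetsov formula gives the optimal bound for short sums in certain families ordered by conductor \cite{Bl2,Ja}. For long sums one has the duality method \cite{DK,TZ,JL,PT}. In a bounded window, where $M\asymp T^{n(n-1)/2}$, the inequality of Pascadi and Thorner \cite{PT} gives $(M^2+N)^{1+\epsilon}$. In this paper we find the true order of magnitude for the cuspidal spectrum.

\subsection{The main result}

Fix $n\ge2$ and $0<c_0<1$. Let $\mu^0\in i\R^n$ satisfy
\begin{equation}\label{eq:regular}
\textstyle\sum_j\mu^0_j=0,\qquad |\mu_j^0|\le T,\qquad |\mu^0_i-\mu^0_j|\ge c_0T\quad(i\ne j).
\end{equation}
Let $\F=\F(\mu^0,V)$ be the set of spherical cuspidal representations $\pi$ in $L^2(\mathrm{PGL}_n(\Z)\backslash\mathrm{PGL}_n(\R))$ whose spectral parameter, suitably ordered, satisfies $\|\mu_\pi-\mu^0\|_\infty\le V$.

For $\m=(m_1,\dots,m_{n-1})\in\mathbb N^{n-1}$ put $|\m|:=m_1m_2^2\cdots m_{n-1}^{n-1}$, and let $\lambda_\pi(\m)$ be the Hecke-normalized Fourier coefficient. Thus $\lambda_\pi(m):=\lambda_\pi(m,1,\dots,1)$ is the $m$-th coefficient of $L(s,\pi)$. Let $\ell(\pi)\asymp L(1,\pi,\mathrm{Ad})$ be the weight defined in \eqref{eq:ell}, and set
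\[
\Delta(N):=\max_{\|a\|_2=1}\sum_{\pi\in\F}\frac1{\ell(\pi)}\Big|\sum_{|\m|\le N}a_\m\lambda_\pi(\m)\Big|^2 .
\]
Let $\Delta_1(N)\le\Delta(N)$ be the same maximum over sequences supported on the indices $(m,1,\dots,1)$. Finally, put $M_r:=T^{r(r-1)/2}V^{r-1}$ and
\[
K(N):=1+\min\Big(\frac{N}{T^{n-1}V},\frac{N^{2/n}}{TV}\Big)+\sum_{r=3}^n\frac{N^{r/n}}{M_r}.
\]
The weighted size of $\F$ has order $M_n$; see Proposition~\ref{prop:mass}.

\begin{theorem}\label{th:main}
There is $V_0=V_0(n,c_0)$ such that, for $V_0\le V\le c_0T/10$ and all $N\ge1$,
\[
\Delta(N)\asymp_{n,c_0}M_nK(N).
\]
Moreover, $\Delta_1(N)\asymp_{n,c_0}M_nK(N)$ for $N\le(T^2V)^n$.
\end{theorem}

There is no loss of an $\epsilon$-power or of a logarithm. For $n\ge3$ it follows that $\Delta(N)\ll M_n+N$ holds precisely when $N\ll T^{n-1}V$ or $N\gg(T^{n-1}V)^n$. For $n=3$ the theorem reads
\[
\Delta(N)\asymp T^3V^2+\min\big(TVN,\,T^2VN^{2/3}\big)+N .
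\]
This answers the three questions above for cusp forms, and it shows that the term $T^2N^{2/3}$ in \cite{Y2} cannot be removed.

\begin{remark}
The upper bound needs neither regularity of $\mu^0$ nor sphericality; see Proposition~\ref{prop:upper}. For the smaller norm $\Delta_1$ our result is incomplete when $n\ge4$. The upper bound holds for all $N$, and it is $O(N)$ once $N\ge(T^{n-1}V)^n$. We do not prove a matching lower bound for $\Delta_1$ beyond $N=(T^2V)^n$.
\end{remark}

\subsection{Application}

Let $p^{\sigma_p(\pi)}$ be the largest modulus of a Satake parameter of $\pi$ at $p$.

\begin{theorem}\label{th:density}
Under the hypotheses of Theorem~\ref{th:main}, for every prime $p$ and $\sigma\ge0$,
\[
\#\{\pi\in\F:\sigma_p(\pi)\ge\sigma\}\ll_{p,\epsilon}M_n\,(T^{n-1}V)^{-2\sigma}\,T^\epsilon .
\]
\end{theorem}

For bounded $V$ this is $M_n^{1-4\sigma/n+\epsilon}$. If $n\ge 3$ and $\sigma>0$, the exponent is smaller than the value $1-2\sigma/(n-1)$ in Sarnak's density hypothesis. For the full ball of radius $T$, Assing and Jana \cite{AJ} have a larger saving than Theorem~\ref{th:density} gives. The point here is that the window may be bounded.

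\subsection{Set-up of the proof}

We work with the dual problem. A linear combination $\sum_\pi b_\pi\lambda_\pi(\m)$ is essentially the Fourier coefficient of one cusp form $\Phi=\sum_\pi b_\pi\varphi_\pi$, provided that the $\varphi_\pi$ have nearly the same Whittaker function. Rankin--Selberg unfolding turns its mean square into the integral of $|\Phi|^2$ against an incomplete Eisenstein series. That series counts primitive lattice points in a box.

Cuspidality confines $\Phi$ to lattices whose consecutive minima have ratios $O(T)$. The $r$-th term of $K(N)$ is the largest count possible when the points span a space of dimension $r$. For the lower bound we construct a cusp form concentrated on lattices that attain this count.

\subsection{The method}

The width of the box is governed by a local question: on how large a set can the Whittaker functions of all $\pi\in\F$ be made to agree? Following Jana--Nelson \cite{JN} and Nelson \cite{Ne}, we prescribe vectors in a rescaled Kirillov model. There the Lie algebra acts by differential operators that depend polynomially on the infinitesimal character. This algebraic fact is close to Kostant's description of Whittaker modules \cite{Ko}, and related identities are used in \cite{Ne}. We deduce that the representations in $\F$ act almost identically on our vector up to distance about $1/V$ from the identity.

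The term $r=2$ of the lower bound is obtained separately, from the functional equations of Dirichlet twists.

\subsection{Functional equation heuristics}

The following explanation of $K(N)$ is not rigorous and is not used below. Let $V\asymp1$, and let $\sigma$ be a cusp form on $\GL_{r-1}$ with level about $Q$ and parameters $O(T)$. The functional equation of $L(s,\pi\times\sigma)$ yields a Dirichlet polynomial of length $N\approx Q^nT^{n(r-1)}$ and norm about $1$ whose value at $\pi$ is the root number. This root number is essentially a function of $\pi$ times a function of $\sigma$, so the polynomials can be added coherently over $\sigma$. Counting twists by $|\det|^{it}$ with $t$ in unit steps, there are about $T^{r(r-1)/2}Q^r\approx N^{r/n}/M_r$ of them.

\section{Notation and Preliminaries}

Implied constants may depend on $n$ and $c_0$. Note that $K(N)\le K(AN)\le AK(N)$ for $A\ge1$.

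\subsection{Groups and measures}

Let $G=\GL_n(\R)$, with centre $Z$, Lie algebra $\g$ and upper unipotent subgroup $U$. Put $\Gamma=\GL_n(\Z)$ and $\X=Z\Gamma\backslash G$. Embed $G'=\GL_{n-1}(\R)$ in the upper left corner and put $U'=U\cap G'$. Let $P$ be the group of matrices with last row $e_n=(0,\dots,0,1)$.

For $x\in\R^{n-1}$ let $\bar u(x)$ be the identity matrix with its last row replaced by $(x,1)$. In the coordinates $g=h\bar u(x)$, $h\in U'\backslash G'$, the measure on $UZ\backslash G$ is $|\det h|^{-1}\d h\d x$. We give $U(\Z)\backslash U$ volume $1$.

For positive diagonal $a$ put $\delta(a)=\prod_{i<j}a_i/a_j$, and let $\delta'$ be its analogue for $G'$. On $G'$ we have $\delta=\delta'\cdot\det$. Set
\[
a_T=\mathrm{diag}(T^{n-1},\dots,T,1),\qquad D=\det a_T,
\]
so that $M_n=DV^{n-1}$. Set also $\widetilde\m=\mathrm{diag}(m_1\cdots m_{n-1},\dots,m_{n-1},1)$, so that $\det\widetilde\m=|\m|$.

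To $g\in\X$ we attach the unimodular lattice $\Lambda_g=|\det g|^{-1/n}\Z^ng$. Let $\rho_1\le\dots\le\rho_n$ be its successive minima, and put $\hgt(g)=\max_i\rho_{i+1}/\rho_i$.

\subsection{Whittaker and Kirillov models}

Put $\psi_T(u)=\exp(2\pi iT\sum_iu_{i,i+1})$ and $\psi=\psi_1$. Let $\pi$ be a generic irreducible unitary representation of $Z\backslash G$, with infinitesimal character $\mu_\pi$. We use two known facts.
\begin{itemize}
\item The form $\int_{U'\backslash G'}W_1\overline{W_2}$ is a $G$-invariant inner product on the Whittaker model $\mathcal W(\pi,\psi_T)$; see \cite{JS,Ba}.
\item Every element of $C_c^\infty(U'\backslash G',\psi_T)$ is the restriction of a function in $\mathcal W(\pi,\psi_T)$; see \cite[Proposition~5]{Jq}.
\end{itemize}
Thus the spaces $\pi^\infty$ of smooth vectors all lie in $\mathcal H:=L^2(U'\backslash G',\psi_T)$, and they all contain the compactly supported smooth functions. We pass from $\psi$ to $\psi_T$ by the isometry $W\mapsto\delta'(a_T)^{-1/2}W(a_T\,\cdot)$.

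Let $z_j$ be the central element of degree $j$ in the enveloping algebra that acts on $\pi$ by the elementary symmetric function $\mathrm e_j(\mu_\pi)$.

\subsection{Automorphic forms}

A smooth vector $\varphi$ in a cuspidal $\pi\subset L^2(\X)$ has the expansion
\begin{equation}\label{eq:fourier}
\varphi(g)=\sum_\m\sum_{\gamma\in U(\Z)\backslash P(\Z)}\frac{\lambda_\pi(\m)}{\delta(\widetilde\m)^{1/2}}W_\varphi(\widetilde\m\gamma g),
\end{equation}
where $W_\varphi$ is its $\psi$-Whittaker coefficient. By Rankin--Selberg theory \cite{JS},
\begin{equation}\label{eq:ell}
\|\varphi\|^2=\ell(\pi)\|W_\varphi\|^2,
\end{equation}
where $\ell(\pi)$ is a fixed multiple of $L(1,\pi,\mathrm{Ad})$. We write $\varphi_\pi(w)$ for the cusp form corresponding to $w\in\pi^\infty\subset\mathcal H$.

By unitarity, $\mu_\pi$ is stable under $\mu\mapsto-\bar\mu$. Hence \eqref{eq:regular} and $V\le c_0T/10$ force $\mu_\pi\in i\R^n$ for $\pi\in\F$.

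\subsection{Duality and unfolding}

By duality, $\Delta(N)$ is the best constant in
\begin{equation}\label{eq:dual}
\sum_{|\m|\le N}\Big\|\sum_{\pi\in\F}\lambda_\pi(\m)w_\pi\Big\|^2\le\Delta(N)\sum_{\pi\in\F}\ell(\pi)\|w_\pi\|^2
\end{equation}
for scalars $w_\pi$. Taking coordinates, we see that \eqref{eq:dual} also holds for $w_\pi\in\mathcal H$.

For $\xi\in\R^n$ with $\xi_n\neq0$ put $x(\xi)=(\xi_1,\dots,\xi_{n-1})/\xi_n$.

\begin{prop}\label{prop:unfold}
Let $f\ge0$ be an even measurable function on $\R^n$. Let $w_\pi^x\in\pi^\infty$ depend continuously on $x\in\R^{n-1}$, and put $\Phi^x=\sum_{\pi\in\F}\varphi_\pi(w^x_\pi)$. Then
\begin{multline*}
D\int_\X\ \sum_{\substack{\xi\in\Lambda_g/\pm1\\ \mathrm{primitive}}}f(\xi)\,|\Phi^{x(\xi)}(g)|^2\d g\\
=\sum_\m\iint\Big|\sum_{\pi}\lambda_\pi(\m)\big(\pi(\bar u(x))w^x_\pi\big)(h)\Big|^2
f\Big(\Big(\frac{|\m|}{D|\det h|}\Big)^{1/n}(x,1)\Big)\frac{\d h\d x}{|\det h|}.
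\end{multline*}
\end{prop}

\begin{proof}
Unfold the left side to $ZP(\Z)\backslash G$ and write $g=p\bar u(x)$ with $p\in P$. The integrand becomes $f(|\det p|^{-1/n}(x,1))\,|\Phi^x(p\bar u(x))|^2$. For fixed $x$ the weight depends only on $|\det p|$. The usual column by column application of Parseval's identity to \eqref{eq:fourier} therefore gives a sum over $\m$ of integrals over $U'\backslash G'$. Now replace $h$ by $\widetilde\m^{-1}a_Th$ and use $\delta=\delta'\cdot\det$.
\end{proof}

\section{Local Estimates}

We first define the test vector. Let $\bar B\subset G'$ be the lower triangular subgroup, so that $U'\bar B$ is open in $G'$. Fix smooth functions $\beta\neq0$ and $0\le\chi\le1$ on $\mathrm{Lie}(\bar B)$, supported near $0$, with $\chi=1$ on a ball centred at $0$ that contains $\supp\beta$. For $1\le V\le T$ and $u\in U'$ put
\[
v(u\exp Y)=c_V\psi_T(u)\beta(VY),\qquad\chi_V(u\exp Y)=\chi(VY).
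\]
Both functions are extended by zero, and $c_V$ is chosen so that $\|v\|=1$. We may assume that $\frac12\le|\det h|\le2$ on the support of every $\chi_V$. Note that $\chi_Vv=\chi_1v=v$.

\begin{prop}\label{prop:local}
Let $\pi,\pi_0$ be generic irreducible unitary representations of $Z\backslash G$. Suppose that $\|\mu_\pi\|_\infty,\|\mu_{\pi_0}\|_\infty\le2T$ and $\|\mu_\pi-\mu_{\pi_0}\|_\infty\le2V$. Then the following hold for $|x|\le1$.
\begin{enumerate}
\item[(a)] $\|\pi(X_1\cdots X_k)v\|\ll_kT^k$ for $X_i$ in a fixed basis of $\g$.
\item[(b)] $\|\pi(\bar u(x))v-\chi_V\,\pi_0(\bar u(x))v\|\ll V|x|$.
\item[(c)] The vectors $v_\pi^x:=\pi(\bar u(-x))\big(\chi_1\,\pi(\bar u(x))v\big)$ satisfy $v^0_\pi=v$ and $\|\partial_x^\alpha v_\pi^x\|\ll_\alpha1$.
\end{enumerate}
\end{prop}

The proof uses a class of differential operators. Let $Y$ denote a basis of $\mathrm{Lie}(G')$, acting on $C^\infty(G')$ by right derivatives. Let $\mathcal A$ be the class of operators $\sum_\alpha p_\alpha(h)(T^{-1}Y)^\alpha$ of bounded order, where each derivative of each $p_\alpha$ is bounded on compact sets, uniformly in $T$, $V$ and the representations. The class $\mathcal A$ is closed under products, and $T[\mathcal A,\mathcal A]\subset\mathcal A$.

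\begin{lemma}\label{lm:diffop}
For bounded $X\in\g$, the operator $\pi(X)$ acts on $\pi^\infty\subset C^\infty(G')$ as $T\mathcal D_{X,\pi}$ with $\mathcal D_{X,\pi}\in\mathcal A$. Moreover, $\mathcal D_{X,\pi}-\mathcal D_{X,\pi_0}\in(V/T)\mathcal A$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the algebra generated by a central variable $\hbar$ and the elements $\hat E_{ij}=\hbar E_{ij}$, where $E_{ij}$ is the standard basis of $\g$. Grade it by $\deg\hbar=1$ and $\deg\hat E_{ij}=1+i-j$. The central element $\hat z_j=\hbar^jz_j$ is homogeneous of degree $j$.

Let $I$ be the right ideal generated by the $\hat E_{i,i+1}-1$ and the $\hat E_{ij}$ with $j>i+1$. It is homogeneous. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal Q=\mathcal U/I$ has no elements of negative degree.

The quotient $\mathcal Q/\hbar\mathcal Q$ is the ring of polynomial functions on the matrices $\xi$ with $\xi_{i,i+1}=1$ and $\xi_{ij}=0$ for $j>i+1$. In it, the $\hat z_j$ become the coefficients of the characteristic polynomial, up to sign. Let $q_j$ be the characteristic polynomial of the upper left $j\times j$ block, with $q_0=1$. Then
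\[
q_n(t)=t\,q_{n-1}(t)-\sum_{j=1}^n\xi_{nj}\,q_{j-1}(t).
\]
Since $q_j$ is monic of degree $j$, each $\xi_{nj}$ is a polynomial in the coefficients of $q_n$ and the entries of the upper left block of size $n-1$. So the monomials $(\hbar Y)^\alpha\hat z^\beta$ span $\mathcal Q/\hbar\mathcal Q$. By induction on the degree, they span $\mathcal Q$ over $\C[\hbar]$.

Now set $\hbar=(2\pi iT)^{-1}$. The functional $W\mapsto W(1)$ on $\mathcal W(\pi,\psi_T)$ vanishes on the image of $I$. Hence
\[
\hbar\,(XW)(1)=\sum_\alpha p_\alpha\big(X;\hbar,\hbar\,\mathrm e_1(\mu_\pi),\dots,\hbar^n\mathrm e_n(\mu_\pi)\big)\,\big((\hbar Y)^\alpha W\big)(1)
\]
for finitely many universal polynomials $p_\alpha$, linear in $X$. Apply this to $\mathrm{Ad}(h)X$ and $\pi(h)W$ with $h\in G'$. This gives a formula for $(XW)(h)$ of the required shape. The numbers $\hbar^j\mathrm e_j(\mu_\pi)$ are bounded, and they change by $O(V/T)$ when $\pi$ is replaced by $\pi_0$.
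\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Since $V\le T$, we have $\|(T^{-1}Y)^\alpha v\|\ll_\alpha1$. The support of $v$ is represented by a fixed compact subset of $\bar B$. Thus (a) follows from Lemma~\ref{lm:diffop}. The bounds in (a) persist for $\pi(g)v$ with $g$ in a compact set.

For (b), write $\bar u(x)=\exp(|x|X)$ with $X$ bounded, and put $w_t=\pi_0(\exp tX)v$. Then $\chi_Vw_t\in\pi^\infty$. The $t$-derivative of $\pi(\exp(-tX))(\chi_Vw_t)$ has the same norm as
\[
T[\chi_V,\mathcal D_{X,\pi_0}]w_t+T(\mathcal D_{X,\pi_0}-\mathcal D_{X,\pi})(\chi_Vw_t).
\]
For $\alpha\neq0$ we have $(T^{-1}Y)^\alpha\chi_V\ll V/T$. By Lemma~\ref{lm:diffop} and (a) for $\pi_0$, both terms therefore have norm $O(V)$. Integrating over $0\le t\le|x|$ gives (b).

For (c), note that the $E_{nj}$ with $j<n$ commute. Hence
\[
\partial_x^\alpha v^x_\pi=\pi(\bar u(-x))\,A\,\pi(\bar u(x))v,
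\]
where $A$ is an iterated commutator of $\chi_1$ with operators $T\mathcal D_{E_{nj},\pi}$. Such an $A$ lies in $\mathcal A$ and is supported in $\supp\chi_1$. Now apply (a).
\end{proof}

Fix $0<\eta<1$ so small that the left side of (b) is at most $1/10$ for $|x|\le\eta/V$. Put $S=\supp\chi_V$ and $w_x=\chi_V\pi_0(\bar u(x))v$. For such $x$,
\begin{equation}\label{eq:coherent}
\supp w_x\subset S,\qquad\|w_x\|\ge\tfrac9{10},\qquad\|\pi(\bar u(x))v-w_x\|\le\tfrac1{10}.
\end{equation}
The vector $w_x$ does not depend on $\pi$.

\section{The Upper Bound}

\begin{prop}\label{prop:upper}
Let $1\le V\le T$. Let $\F$ be any finite set of cuspidal representations in $L^2(\X)$ whose infinitesimal characters have sup-norm at most $2T$ and mutual distances at most $2V$. Then $\Delta(N)\ll_nM_nK(N)$.
\end{prop}

We need one lemma on lattices and one on cusp forms.

\begin{lemma}\label{lm:lattice}
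Let $\mathcal B=\{\xi:|\xi_n|\le L,\ |\xi_j|\le L/V\text{ for }j<n\}$. If $\hgt(g)\le y$, then the number of primitive points of $\Lambda_g$ in $\mathcal B$ is
\[
\ll1+\frac{\min\big(L^ny^{(n-1)(n-2)/2},\,L^2y^{n-2}\big)}V+\sum_{r=3}^n\frac{L^ry^{r(n-r)/2}}{V^{r-1}}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_g\cap\mathcal B$ span a space $E$ of dimension $r$. If $r\le1$, there are at most two primitive points. Otherwise Blichfeldt's inequality and Minkowski's second theorem bound the number of points by
\[
\ll\frac{\mathrm{vol}(\mathcal B\cap E)}{\mathrm{covol}(\Lambda_g\cap E)}\ll\frac{L^r}{V^{r-1}\rho_1\cdots\rho_r}.
\]
Since $\rho_1\cdots\rho_n\asymp1$, we have
\[
(\rho_1\cdots\rho_r)^{-n}\asymp\prod_{i\le r<j}\rho_j/\rho_i\le y^{nr(n-r)/2}.
\]
If $r=2$, we also have $\rho_2\ll L$. This gives the second bound $(\rho_1\rho_2)^{-1}\asymp\rho_3\cdots\rho_n\ll L^{n-2}y^{(n-1)(n-2)/2}$.
\end{proof}

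\begin{lemma}\label{lm:cusp}
For a smooth cusp form $\Phi$ and $y\ge1$,
\[
\int_{\hgt(g)>y}|\Phi(g)|^2\d g\ll_ky^{-2k}\sum\|X_1\cdots X_k\Phi\|^2,
\]
where the $X_i$ run through a basis of $\g$.
\end{lemma}

\begin{proof}
For $g=uak$ in a Siegel set we have $\rho_{n+1-i}/\rho_{n-i}\asymp a_i/a_{i+1}$. So it suffices to treat the part where $a_i/a_{i+1}\gg y$, for each $i$. Let $U_i$ be the abelian unipotent radical of the $i$-th maximal parabolic. Fibre this part by the tori $U_i(\Z)\backslash U_i$. On each torus $\Phi$ has mean zero, so its $L^2$-norm is bounded by that of its $k$-th derivatives along the torus. Differentiation along a basis vector $E\in\mathrm{Lie}(U_i)$ is right differentiation by $\mathrm{Ad}(g^{-1})E$, which has norm $O(1/y)$. Finally, a Siegel set covers $\X$ with bounded multiplicity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix $\pi_0\in\F$. Choose scalars $b_\pi$ with $\sum\ell(\pi)|b_\pi|^2=1$ that give equality in \eqref{eq:dual}. Let $|x|\le\eta/V$, and write $\pi(\bar u(x))v=w_x+r_\pi$. We apply the triangle inequality and bound the contribution of the vectors $b_\pi r_\pi$ by \eqref{eq:dual}. With \eqref{eq:coherent}, this gives
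\[
\Big(\sum_{|\m|\le N}\Big\|\sum_\pi b_\pi\lambda_\pi(\m)\pi(\bar u(x))v\Big\|_{L^2(S)}^2\Big)^{1/2}\ge\Big(\frac9{10}-\frac1{10}\Big)\Delta(N)^{1/2}.
\]

Apply Proposition~\ref{prop:unfold} with $w^x_\pi=b_\pi v$ and $f=1_{\mathcal B}$, where $L=(2N/D)^{1/n}$. On the right side we keep only $|\m|\le N$, $h\in S$ and $|x|\le\eta/V$. There $f=1$. With $\Phi=\sum_\pi b_\pi\varphi_\pi(v)$ we obtain
\[
\Delta(N)\ll M_n\int_\X|\Phi(g)|^2\,\#\{\xi\in\Lambda_g\cap\mathcal B\text{ primitive}\}\d g .
\]

For $y=T$ the bound of Lemma~\ref{lm:lattice} is $\asymp K(N)$. For $y=2^jT$ it is $\ll2^{n^2j}K(N)$. We have $\|\Phi\|=1$. By Proposition~\ref{prop:local}(a) and Lemma~\ref{lm:cusp}, the mass of $|\Phi|^2$ on $\hgt(g)>2^jT$ is $O_k(2^{-2kj})$. Take $k=n^2$ and sum over $j\ge0$.
\end{proof}

\section{Lower Bounds}

We return to $\F=\F(\mu^0,V)$ with $V_0\le V\le c_0T/10$ and $V_0$ large. Let $\pi_0$ be the spherical principal series of $G$ with parameter $\mu^0$. It need not be automorphic.

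\subsection{The size of the family}

\begin{prop}\label{prop:mass}
We have $\omega:=\sum_{\pi\in\F}\ell(\pi)^{-1}\asymp M_n$.
\end{prop}

We use a Poincar\'e series translated by $a_T$, so that only the trivial Weyl element contributes to its inner products; compare \cite{Ja,AJ}. The non-cuspidal spectrum is removed using a relation between its Satake and spectral parameters observed by Lindenstrauss and Venkatesh \cite{LV}.

\begin{proof}
The upper bound is Proposition~\ref{prop:upper} with $N=1$. For the lower bound it suffices to show that $\omega\gg D$ for one fixed radius $V_1$ and all large $T$. Indeed, a window of radius $V$ contains $\gg V^{n-1}$ disjoint windows of radius $V_1$. Their centres satisfy \eqref{eq:regular} with $(2T,c_0/4)$ in place of $(T,c_0)$.

Let $W_0\in\mathcal W(\pi_0,\psi_T)$ be a spherical unit vector. Its derivatives of order $k$ have norm $O(T^k)$. At a diagonal matrix $a$, the element $E_{i,i+1}$ multiplies $W_0$ by $2\pi iTa_i/a_{i+1}$. So each ratio $a_i/a_{i+1}$ has bounded second moment for the measure $|W_0|^2\d h$.

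By Stade's formula \cite{St}, for $s>0$ the integral $\int|W_0|^2|\det h|^{s-1}\d h$ is proportional to
\[
D^{-s}\,\Gamma_\R(ns)^{-1}\prod_{i,j}\Gamma_\R(s+\mu^0_i-\mu^0_j),\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2).
\]
Comparing $s=\frac12$ with $s=1$ and using \eqref{eq:regular}, we get $\int|W_0|^2|\det h|^{-1/2}\d h\ll1$. Hence half of the mass of $|W_0|^2$ lies in a fixed compact subset of $U'\backslash G'$. We can therefore fix $\kappa\in C_c^\infty(UZ\backslash G/\mathrm O(n))$ such that $F=\kappa W_0$ has norm $\asymp1$ in $L^2(UZ\backslash G,\psi_T)$.

Let $\mathcal P$ be the unit vector of $L^2(\X)$ proportional to $\sum_{\gamma\in\pm U(\Z)\backslash\Gamma}F(a_T^{-1}\gamma g)$. For $T$ large, two terms overlap only if they differ by an upper triangular matrix. Terms that differ by a non-central sign matrix transform under different characters of $U$, so they are orthogonal. Let $\nu$ be the spectral measure of $\mathcal P$. It is a probability measure on the spherical automorphic spectrum, and it has three properties.

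First, unfolding and Cauchy--Schwarz give, for $\varphi$ in a cuspidal $\pi$,
\[
|\langle\varphi,\mathcal P\rangle|^2\ll\frac{\delta'(a_T)}{\delta(a_T)}\|W_\varphi\|^2.
\]
Thus $\nu(\{\pi\})\ll(D\ell(\pi))^{-1}$.

Second, $(z_j-\mathrm e_j(\mu^0))F=[z_j,\kappa]W_0$ has norm $O(T^{j-1})$. By Chebyshev's inequality, $\nu$ gives mass at least $\frac34$ to the set where $\mathrm e_j(\mu)-\mathrm e_j(\mu^0)\ll T^{j-1}$ for all $j$. By \eqref{eq:regular} and Rouch\'e's theorem, this set lies in a window of fixed radius $V_1$.

Third, let $T_\m$ be the Hecke operator with eigenvalues $\lambda_\pi(\m)$. By Shintani's formula \cite{Sh}, the $\psi$-coefficient of $T_\m\mathcal P$ at $g$ is a multiple of the coefficient of $\mathcal P$ for the character $\psi(\widetilde\m\,\cdot\,\widetilde\m^{-1})$ at $\widetilde\m^{-1}g$. Fix $\m\ne(1,\dots,1)$ and let $g\in a_T\supp F$ with $T$ large. Only upper triangular $\gamma$ contribute to $\mathcal P$ on $U\widetilde\m^{-1}g$, so this coefficient vanishes. Hence $\int\lambda_\pi(\m)\d\nu=0$. By the Stone--Weierstrass theorem, the joint distribution under $\nu$ of the Satake parameters at $2$ and $3$ tends to the product of the Sato--Tate measures.

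A non-cuspidal representation in the spectrum is a constituent of one induced from cuspidal data on a proper Levi subgroup. The first factor has some rank $j<n$ and a central character $|\cdot|^s$. Then $s$ is a sum of $j$ coordinates of the spectral parameter, and at each prime $p$ some $j$ Satake parameters have product $p^{-s}$.

Take any sequence of centres with $T\to\infty$. Pass to a subsequence along which all $2^{\mu^0_i}$ and $3^{\mu^0_i}$ converge. The parameters at $2$ and $3$ of non-cuspidal representations in the window then accumulate on a compact set. On its tempered part, the pair of products lies on finitely many arcs in the two-dimensional torus. So this set has Sato--Tate measure zero, and the non-cuspidal mass in the window tends to $0$.

It follows that $\nu(\F(\mu^0,V_1))\ge\frac12$ for large $T$. The first property now gives $\omega\gg D$.
\end{proof}

\subsection{Concentration in the cusp}

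\begin{prop}\label{prop:cusp}
There is a constant $C$ such that $\Delta(CN)\gg M_nN^{r/n}/M_r$ whenever $2\le r\le n$ and $N\ge(T^{r-1}V)^n$.
\end{prop}

\begin{proof}
With $v^x_\pi$ as in Proposition~\ref{prop:local}(c), put $\Phi^x=\sum_{\pi\in\F}\ell(\pi)^{-1}\varphi_\pi(v_\pi^x)$. Let $\mathcal R$ be the set of matrices
\[
g=u\,a_T\,h\,\bar u(x),\qquad h\in S\cap\bar B,\quad|x|\le\eta/V,
\]
with $u$ in a bounded fundamental domain for $U(\Z)\backslash U$. For $T$ large, $\mathcal R$ injects into $\X$. Indeed, an element of $\Gamma$ relating two of its points has entries $O(1/T)$ below the diagonal. It is thus upper triangular, and comparing diagonals shows that it lies in $\pm U(\Z)$.

Apply Bessel's inequality in $u$, keeping only the character $\psi$. With \eqref{eq:coherent} and Proposition~\ref{prop:mass}, this gives
\[
\int_{\mathcal R}|\Phi^0|^2\gg\frac1D\int_{|x|\le\eta/V}\Big\|\sum_\pi\frac{\pi(\bar u(x))v}{\ell(\pi)}\Big\|^2_{L^2(S)}\d x\gg\frac{\omega^2}{M_n}\gg\omega .
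\]
Let $C_1$ be a constant. By Proposition~\ref{prop:local}(c), $\|\partial^\alpha_x\Phi^x\|^2\ll_\alpha\omega$. The Sobolev embedding on the unit ball in $x$ therefore yields
\[
\int_\X\sup_{|x|\le C_1/V}|\Phi^x(g)-\Phi^0(g)|^2\d g\ll(C_1/V)^2\omega .
\]
If $V_0$ is large in terms of $C_1$, we conclude that
\begin{equation}\label{eq:inf}
\int_{\mathcal R}\inf_{|x|\le C_1/V}|\Phi^x(g)|^2\d g\gg\omega .
\end{equation}

Put $R=N^{1/n}$. Let $\mathcal Z$ be the set of integer vectors $k=(0,\dots,0,k_r,\dots,k_1)$ with
\[
R\le k_1\le2R,\qquad1\le k_j\le\frac R{VT^{j-1}}\quad(2\le j\le r),\qquad(k_1,k_2)=1 .
\]
These vectors are primitive. Since $R\ge T^{r-1}V$, we have $\#\mathcal Z\gg R^r/M_r$.

Every $g\in\mathcal R$ has the form $a_T(1+O(1/V))$, because $a_T^{-1}ua_T=1+O(1/T)$. Hence $kg=k_1e_n+O(R/V)$ for $k\in\mathcal Z$. For a suitable $C_1$, the corresponding points of $\Lambda_g$ all lie in
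\[
\{\xi:\ |x(\xi)|\le C_1/V,\ \ |\xi_n|\le C_1RD^{-1/n}\}.
\]

Let $f$ be the indicator function of this set, and apply Proposition~\ref{prop:unfold} to $\Phi^x$. By \eqref{eq:inf}, the left side is $\gg D\,\omega\,\#\mathcal Z$. On the right side, $\pi(\bar u(x))v^x_\pi=\chi_1\pi(\bar u(x))v$ has norm at most $1$ and is supported where $|\det h|\asymp1$. So only $|\m|\le CN$ contribute. By \eqref{eq:dual}, the right side is $\ll V^{1-n}\Delta(CN)\,\omega$. Thus $\Delta(CN)\gg M_n\,\#\mathcal Z$.
\end{proof}

\subsection{Dirichlet twists}

\begin{prop}\label{prop:twists}
There is a constant $C$ such that $\Delta_1(CN)\gg M_nK(N)$ for $N\le(T^2V)^n$.
\end{prop}

\begin{proof}
In this range $K(N)$ has the order of its first two terms. For $\pi\in\F$ and an even primitive character $\theta$ modulo $q$, the function $L(s,\pi\times\theta)$ is entire and
\[
L(1-s,\widetilde\pi\times\bar\theta)=\varepsilon_\theta\,q^{n(s-1/2)}\gamma(s,\mu_\pi)L(s,\pi\times\theta).
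\]
Here $\gamma(s,\mu)=\prod_j\Gamma_\R(s+\mu_j)/\Gamma_\R(1-s-\mu_j)$, and $\varepsilon_\theta$ has modulus $1$ and is independent of $\pi$. The Satake parameters at $p$ are bounded by $p^{1/2}$ \cite{JS}. So we can fix an integer $B\ge2$ such that all these $L$-functions are within $\frac1{10}$ of $1$ on $\Re s=1+B$.

Let $Q\ge1$ and $s_0=it_0\in i\R$. With a small constant $\eta_1>0$ to be fixed, put
\[
d=\min_j|s_0+\mu^0_j|,\qquad H=\eta_1d/V,\qquad\mathcal C=Q^n\prod_j|s_0+\mu_j^0| .
\]
If $N\le T^n$, take $Q=1$ and $s_0=-\mu^0_1+ic_0N/(2T^{n-1})$. If $N>T^n$, take $Q=N^{1/n}/T$ and $t_0=(1+B/\eta_1)T$.

The inequality $H<B$ can occur only in the first case. Then $K(N)\ll1$, and $\Delta_1(N)\ge\omega$ suffices. So we may assume that
\begin{equation}\label{eq:choice}
H\ge B,\qquad\mathcal C\asymp N,\qquad Q^2H\asymp K(N).
\end{equation}

\emph{The sequence.} Let $\Theta$ be the set of even primitive characters with conductor in $[Q,10Q]$, so that $\#\Theta\asymp Q^2$. Put
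\[
p(s)=\prod_{j=1}^n\prod_{k=0}^{B+1}\frac{s+\mu_j^0+k}{s_0+\mu^0_j+k},\qquad
G_q(s)=q^{n(s-1/2)}\gamma(s,\mu^0)\,p(s)\,e^{(s-s_0)^2/H^2}.
\]
Write $s=\sigma+it$. The function $G_q$ is holomorphic for $|\sigma|\le B$. For each $j$ we have $1+|s+\mu_j^0|\ll|s_0+\mu^0_j|(1+|t-t_0|/d)$. Stirling's formula therefore gives
\[
G_q(s)\ll\mathcal C^{\sigma-1/2}e^{-(t-t_0)^2/(2H^2)}\qquad(|\sigma|\le B).
\]
Define
\[
a_m=\sum_{\theta\in\Theta}\varepsilon_\theta\,\theta(m)\,\frac1{2\pi i}\int_{(\sigma)}G_q(s)m^{-s}\d s .
\]

Gallagher's large sieve \cite{Ga}, for conductors $O(Q)$, a $t$-interval of length $H$ and $m\ll y$, has constant $O(y+Q^2H)$. Apply its dual to successive intervals of length $H$. This gives
\[
\sum_{y\le m<2y}|a_m|^2\ll(y+Q^2H)\,y^{-2\sigma}\mathcal C^{2\sigma-1}Q^2H .
\]
We have $Q^2H\ll\mathcal C$. Taking $\sigma=-\frac12$ or $\sigma=2$, we obtain
\begin{equation}\label{eq:norm}
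\sum_{y\le m<2y}|a_m|^2\ll\min\big(y/\mathcal C,(\mathcal C/y)^3\big)\,Q^2H .
\end{equation}

\emph{Its values.} Let $\pi\in\F$. Take $\sigma=B$, sum over $m$, move the line to $\sigma=-B$ and use the functional equation. With $R(s)=p(s)\gamma(s,\mu^0)/\gamma(s,\mu_\pi)$, we find
\[
\sum_ma_m\lambda_\pi(m)=\sum_{\theta\in\Theta}\frac1{2\pi i}\int_{(-B)}L(1-s,\widetilde\pi\times\bar\theta)R(s)e^{(s-s_0)^2/H^2}\d s .
\]
On this line Stirling's formula gives $R(s)\ll(1+|t-t_0|/d)^{O(1)}$. For $|t-t_0|\le d/2$ it also gives $|R(s)|\asymp1$ and $R'(s)/R(s)\ll V/d$. These bounds are uniform for small $\eta_1$. Put $R_0=R(s_0-B)$. Then on the whole line
\[
R(s)-R_0\ll\frac{V|t-t_0|}d\Big(1+\frac{|t-t_0|}d\Big)^{O(1)}.
\]

Replacing $R(s)$ by $R_0$ thus changes each integral by $O(\eta_1H)$. Replacing the $L$-function by $1$ then leaves $R_0H/(2\sqrt\pi)$, with relative error at most $e^{B^2/H^2}/10\le e/10$. Fix $\eta_1$ so that the total relative error is at most $\frac12$. Since $R_0$ is independent of $\theta$, we get $|\sum_ma_m\lambda_\pi(m)|\gg Q^2H$. Proposition~\ref{prop:mass} now yields
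\begin{equation}\label{eq:large}
\sum_{\pi\in\F}\frac1{\ell(\pi)}\Big|\sum_ma_m\lambda_\pi(m)\Big|^2\gg M_n(Q^2H)^2 .
\end{equation}

\emph{Truncation.} By Proposition~\ref{prop:upper}, \eqref{eq:choice} and \eqref{eq:norm}, the block $m\asymp2^j\mathcal C$ has weighted mean square $O(2^{-2j}M_n(Q^2H)^2)$ for $j\ge0$. So \eqref{eq:large} remains true when $m$ is restricted to $m\le CN$, with $C$ a large constant. Since $\|a\|_2^2\ll Q^2H$ by \eqref{eq:norm}, the proposition follows.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The upper bounds are Proposition~\ref{prop:upper}. For the lower bounds, we have $K(N/C)\gg K(N)$, and bounded $N$ are covered by $\Delta_1(N)\ge\omega\gg M_n$. So it suffices to bound $\Delta(CN)$ and $\Delta_1(CN)$ from below by $M_nK(N)$.

For $N\le(T^2V)^n$ this is Proposition~\ref{prop:twists}. Otherwise let $r\le n$ be the largest integer with $N^{1/n}\ge T^{r-1}V$. Then $r\ge2$. Since $M_j/M_{j-1}=T^{j-1}V$, we have $K(N)\asymp N^{r/n}/M_r$, and Proposition~\ref{prop:cusp} applies.
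\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:density}]
We argue as in \cite{Bl2}. Let $\alpha_1,\dots,\alpha_n$ be the Satake parameters of $\pi$ at $p$, with $|\alpha_1|$ maximal. Then
\[
(1-\alpha_1x)^{-1}=\prod_{i\ge2}(1-\alpha_ix)\sum_{j\ge0}\lambda_\pi(p^j)x^j .
\]
Comparing coefficients of $x^l$ gives
\[
p^{2l\sigma_p(\pi)}\ll_p\sum_{j=0}^{n-1}|\lambda_\pi(p^{l-j})|^2\qquad(l\ge n).
\]
Choose $l\ge n$ with $p^l\asymp_pT^{n-1}V$, so that $K(p^l)\ll_p1$. By \cite{Li} we have $\ell(\pi)\ll_\epsilon T^\epsilon$. Theorem~\ref{th:main}, applied to sequences with a single non-zero term, then gives
\[
\sum_{\pi\in\F}(T^{n-1}V)^{2\sigma_p(\pi)}\ll_{p,\epsilon}M_nT^\epsilon .
\]
Restricting the sum to $\sigma_p(\pi)\ge\sigma$ proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ} E.~Assing and S.~Jana. On the spectral aspect density hypothesis and application. arXiv preprint, 2025.

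\bibitem{Ba} E.~M. Baruch. A proof of Kirillov's conjecture. \emph{Ann. of Math.} 158 (2003).

\bibitem{Bl1} V.~Blomer. Applications of the Kuznetsov formula on $\GL(3)$. \emph{Invent. Math.} 194 (2013).

\bibitem{Bl2} V.~Blomer. Density theorems for $\GL(n)$. \emph{Invent. Math.} 232 (2023).

\bibitem{BB} V.~Blomer and J.~Buttcane. Global decomposition of $\GL(3)$ Kloosterman sums and the spectral large sieve. \emph{J. Reine Angew. Math.} 757 (2019).

\bibitem{FDH} A.~de Faveri, A.~Dunn and J.~Hoffstein. Non-orthogonality of the cubic and quartic large sieves via Rankin--Selberg. arXiv:2607.07911.

\bibitem{DI} J.-M. Deshouillers and H.~Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. \emph{Invent. Math.} 70 (1982).

\bibitem{DK} W.~Duke and E.~Kowalski. A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. \emph{Invent. Math.} 139 (2000).

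\bibitem{DR} A.~Dunn and M.~Radziwi\l\l. Bias in cubic Gauss sums: Patterson's conjecture. \emph{Ann. of Math.} 200 (2024).

\bibitem{Ga} P.~X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.} 11 (1970).

\bibitem{IL} H.~Iwaniec and Xiaoqing Li. The orthogonality of Hecke eigenvalues. \emph{Compos. Math.} 143 (2007).

\bibitem{Jq} H.~Jacquet. Distinction by the quasi-split unitary group. \emph{Israel J. Math.} 178 (2010).

\bibitem{JS} H.~Jacquet and J.~Shalika. On Euler products and the classification of automorphic representations I. \emph{Amer. J. Math.} 103 (1981).

\bibitem{Ja} S.~Jana. Applications of analytic newvectors for $\GL(n)$. \emph{Math. Ann.} 380 (2021).

\bibitem{JN} S.~Jana and P.~D. Nelson. Analytic newvectors for $\GL_n(\R)$. arXiv:1911.01880.

\bibitem{JL} J.~Jung and M.~Lee. Linnik problem for Maass--Hecke cuspforms and effective multiplicity one theorem. arXiv:2502.16046.

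\bibitem{Ju} M.~Jutila. On spectral large sieve inequalities. \emph{Funct. Approx. Comment. Math.} 28 (2000).

\bibitem{Ko} B.~Kostant. On Whittaker vectors and representation theory. \emph{Invent. Math.} 48 (1978).

\bibitem{Li} Xiannan Li. Upper bounds on $L$-functions at the edge of the critical strip. \emph{Int. Math. Res. Not.} (2010).

\bibitem{LV} E.~Lindenstrauss and A.~Venkatesh. Existence and Weyl's law for spherical cusp forms. \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{Ne} P.~D. Nelson. Bounds for standard $L$-functions. arXiv:2109.15230.

\bibitem{PT} A.~Pascadi and J.~Thorner. Large sieves for $\GL_n$ and applications. arXiv:2508.14888.

\bibitem{Sh} T.~Shintani. On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields. \emph{Proc. Japan Acad.} 52 (1976).

\bibitem{St} E.~Stade. Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals. \emph{Israel J. Math.} 127 (2002).

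\bibitem{TZ} J.~Thorner and A.~Zaman. An unconditional $\GL_n$ large sieve. \emph{Adv. Math.} 378 (2021).

\bibitem{Y1} M.~P. Young. Bilinear forms with $\GL_3$ Kloosterman sums and the spectral large sieve. \emph{Int. Math. Res. Not.} (2016).

\bibitem{Y2} M.~P. Young. An improved spectral large sieve inequality for $\mathrm{SL}_3(\Z)$. arXiv:2102.02796.

\end{thebibliography}

\end{document}
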